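\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ordRes}{\operatorname{ordRes}}
\newcommand{\MinResLoc}{\operatorname{MinResLoc}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\hcrit}{\widehat{h}_{\rm crit}}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BPP}{{\bf P}^1}
\newcommand{\BHH}{{\bf H}^1}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\begin{document}
\title{Integral Points in Orbits of Minimal Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

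\begin{abstract}
Let $\varphi(z)\in\QQ(z)$ have degree $d\ge2$ and minimal resultant. Silverman conjectured that if $\varphi^2$ is not a polynomial, the number of integers in an infinite orbit of $\varphi$ is bounded in terms of $d$ alone. We prove this unconditionally whenever $\infty$ is not preperiodic, and more generally whenever the orbit of $\infty$ has more than $C(d)$ points. Thus the conjecture holds outside a proper Zariski closed set of maps of degree $d$, with no restriction on the primes of bad reduction. For the same maps we bound the number of integral preperiodic points uniformly. Both results follow from a uniform lower bound for denominators, valid for $S$-integers in number fields.
\end{abstract}

\maketitle

Let $K$ be a number field, and let $\varphi(z)\in K(z)$ have degree $d\ge2$. At a finite place $v$ of $K$, write $\varphi$ as a quotient of two forms of degree $d$ whose coefficients are $v$-integral and include a unit. Denote the valuation of their resultant by $\ordRes_v(\varphi)$. We call $\varphi$ \emph{minimal at $v$} if no conjugate of $\varphi$ under $\GL_2(K_v)$ has a smaller value of $\ordRes_v$. A map over $\QQ$ is \emph{minimal} if it is minimal at each prime. Bruin and Molnar (\cite{BM}, \S2) showed that each map over $\QQ$ has a minimal conjugate, and that minimality is equivalent to Silverman's ``affine minimality''.

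Silverman \cite{Si1} proved that if $\varphi^2=\varphi\circ\varphi$ is not a polynomial, an orbit $\{\alpha,\varphi(\alpha),\varphi^2(\alpha),\ldots\}$ contains only finitely many integers. Rescaling the coordinate makes this number as large as one likes. By analogy with Lang's conjecture on integral points of minimal Weierstrass equations, he proposed that rescaling is the only source of such examples (\cite{Si2}, Conjecture 3.47).

\medskip
\noindent{\bf Conjecture} (Silverman). {\em Let $\varphi(z)\in\QQ(z)$ be minimal of degree $d\ge2$, with $\varphi^2$ not a polynomial. Then the number of integers in an infinite orbit of $\varphi$ is bounded by a constant depending only on $d$.}
\medskip

This conjecture prompted the study of minimal models in \cite{BM}. Rumely \cite{Ru1, Ru2} then described minimal models geometrically. He showed that the resultant defines a convex function on the Berkovich line, whose minimum is attained on the barycenter of a canonical system of weights.

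For the conjecture itself, the known general bounds depend on the map. That of Hsia and Silverman \cite{HS} grows with the ratio of the height of $\varphi$ to the canonical height $\hh_\varphi(\alpha)$. Controlling this ratio is the subject of the dynamical Lang conjecture (\cite{Si2}, Conjecture 4.98), which is open. Yap \cite{Y2}, extending work of Benedetto \cite{Be} and Looper on polynomials, controls it in terms of the number of places of bad reduction. Further results concern one-parameter families and averages \cite{Hi, GH}, and polynomials \cite{Y1}. The obstacle in general is the possible existence of many points of very small canonical height, for a map with many bad primes. We do not rule such points out. We show instead that in a minimal model, few of them can be integers.

\medskip
\noindent{\bf Theorem A} (Uniform Boundedness of Integers in Orbits).
{\em For each $d\ge2$ there is a constant $C(d)$ with the following property. Let $\varphi(z)\in\QQ(z)$ be minimal of degree $d$. Suppose that $\infty$ is not preperiodic, or merely that its orbit has more than $C(d)$ points. Then each orbit of $\varphi$ in $\PP^1(\QQ)$ contains at most $C(d)$ integers, and at most $C(d)$ integers are preperiodic for $\varphi$.}
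\medskip

The excluded maps satisfy $\varphi^i(\infty)=\varphi^j(\infty)$ for some $0\le i<j\le C(d)$, so they lie on finitely many hypersurfaces in the space of maps of degree $d$. We do not prove the conjecture for them. Example B in \S\ref{ExSection} indicates the difficulty.

Theorem A is a special case of a lower bound for denominators. Let $S$ be a finite set of places of $K$ containing the archimedean ones. For $x\in K$ put
\[
\den_S(x)=\sum_{v\notin S}\frac{[K_v:\QQ_v]}{[K:\QQ]}\log^+|x|_v ,
\]
where $|\cdot|_v$ extends a standard absolute value on $\QQ$. When $K=\QQ$ and $S=\{\infty\}$, this is the logarithm of the denominator of $x$. Write $h(\chi)$ for the projective Weil height of the coefficients of a map $\chi$, and set
\[
h_*(\varphi)=1+\inf\{h(\chi):\chi\text{ is conjugate to $\varphi$ over }\overline{\QQ}\}.
\]

\medskip
\noindent{\bf Theorem B} (Uniform Lower Bound for Denominators).
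{\em For each $d\ge2$ and $s\ge1$ there are constants $C$ and $\varepsilon>0$ with the following property. Let $K$ be a number field, let $\#S\le s$, and let $\varphi(z)\in K(z)$ have degree $d$. Suppose $\varphi$ is minimal at each $v\notin S$, and the orbit of $\infty$ has more than $C$ points. Then

$(A)$ At most $C$ points $x\in K$ satisfy $\hh_\varphi(x)+\den_S(x)\le\varepsilon\, h_*(\varphi)$.

$(B)$ In each orbit of $\varphi$ in $\PP^1(K)$, all but at most $C$ of the points $x\neq\infty$ satisfy
$\den_S(x)\ge\varepsilon\big(\hh_\varphi(x)+h_*(\varphi)\big)$.}
\medskip

The main work is in part (A). A large set of small points is nearly equidistributed at all places at once, while integers avoid the residue class of $\infty$ at every prime. Hence these residue classes must carry almost no equilibrium measure, and $\infty$ must itself be a small point. Its orbit is then nearly equidistributed too, so $\varphi$ expands the residue classes at the rate given by the Lyapunov exponents. Minimality bounds the room available for this expansion. A theorem of Ingram leaves only Latt\`es maps, and for these we use Rumely's Weight Formula to locate the minimal model.

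We fix notation in \S\ref{BasicSection} and prove the equidistribution estimate in \S\ref{EnergySection}. The energy method used there is due to Baker \cite{Ba} and to Favre and Rivera-Letelier \cite{FRL1}. The idea of applying such estimates at all bad places simultaneously goes back to Hindry and Silverman \cite{HiS}, and in dynamics to Looper \cite{Lo}. In \S\ref{IntSection} we draw the consequences of integrality. The expansion argument occupies \S\ref{ExpSection}, and Latt\`es maps are treated in \S\ref{LattesSection}. In \S\ref{LargeSection} we handle points of large height and finish the proofs. Two examples are given in \S\ref{ExSection}.

\section{\bf Basic Facts and Notation.}\label{BasicSection}

Fix $d$ and $s$. Constants implied by $\ll$ and $O(\cdot)$ depend only on $d$ and $s$, unless indicated otherwise. Note that $[K:\QQ]\le2s$. Enlarging $S$ decreases $\den_S$, so we can and will assume that $S$ contains the places above $2$ and $3$. Throughout the proofs, $\varphi$ is minimal at each $v\notin S$. We abbreviate $\hh_\varphi$ to $\hh$. Since we will use more than one coordinate on $\PP^1$, we write $\beta$ for the point $z=\infty$.

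Let $\Fix$ be the set of fixed points of $\varphi$. Let $K'$ be the field generated over $K$ by $\varphi^{-2}(\Fix)$ and the critical points, so $[K':\QQ]\ll1$. From now on $v$ denotes a place of $K'$, and $S$ denotes the set of places above the original $S$. \emph{All sums over places are taken with the weights $N_v=[K'_v:\QQ_v]/[K':\QQ]$, which we omit from the notation.} We have $\#S\ll1$ and $1\ll N_v\le1$. Put $a_v=1$ if $v$ is archimedean and $a_v=0$ otherwise, so that $\sum_va_v=1$.

Let $\CC_v$ be the completion of an algebraic closure of $K'_v$. For finite $v$, let $\BPP_v$ be the Berkovich line over $\CC_v$, and let $\rho$ be the path distance on $\BHH_v=\BPP_v\setminus\PP^1(\CC_v)$, normalized using the natural logarithm. For $\xi\in\BHH_v$, write $(x|y)_\xi$ for the length of $[\xi,x]\cap[\xi,y]$.

\medskip
{\bf Green's functions.}
Choose a coordinate, and a homogeneous lift $\Phi$ of $\varphi$ in that coordinate. Give $\CC_v^2$ the sup norm if $v$ is finite, and the Euclidean norm otherwise. Put $G_v(X)=\lim d^{-n}\log\|\Phi^n(X)\|_v$. For $x,y\in\PP^1(\CC_v)$ with lifts $X,Y$, the Arakelov-Green function is
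\[
g_v(x,y)=-\log|X\wedge Y|_v+G_v(X)+G_v(Y)-\frac{\log|\Res(\Phi)|_v}{d(d-1)} .
\]
It does not depend on the lifts or on the coordinate. For finite $v$ it extends to a symmetric function on $\BPP_v\times\BPP_v$, continuous in each variable separately. Let $\mu_v$ be the equilibrium measure of $\varphi$. We use the following standard facts (see \cite{BR}, Chapters 8 and 10, and \cite{FRL1}).

\begin{itemize}
\item[(G1)] $\sum_vg_v(x,y)=\hh(x)+\hh(y)$ for distinct $x,y\in\PP^1(K')$, and likewise over finite extensions of $K'$.
\item[(G2)] $g_v(\varphi(x),y)=\sum_{\varphi(y')=y}g_v(x,y')$, counting preimages with multiplicity. For finite $v$ this holds on all of $\BPP_v$.
\item[(G3)] $\int g_v(x,y)\,d\mu_v(y)=0$ for each $x$. The form $\langle\nu,\nu'\rangle_v=\iint g_v\,d\nu\,d\nu'$ is positive semidefinite on the real span of the probability measures with continuous potentials.
\end{itemize}

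Let $\lambda_v(x,y)=-\log\big(|X\wedge Y|_v/(\|X\|_v\|Y\|_v)\big)\ge0$ be the chordal proximity in the chosen coordinate. It satisfies
\begin{equation}\label{Triangle}
\lambda_v(x,y)\ge\min\big(\lambda_v(x,x'),\lambda_v(x',y)\big)-a_v\log2 .
\end{equation}
The definition of $g_v$ gives
\begin{equation}\label{Split}
g_v(x,y)=\lambda_v(x,y)+\Gamma_v(x)+\Gamma_v(y)
\end{equation}
with $\Gamma_v$ continuous. For finite $v$, (\ref{Split}) holds on $\BPP_v$, with $\lambda_v(x,y)=(x|y)_\xi$ for $\xi$ the Gauss point of the coordinate.

Write $\delta_v(\xi)=g_v(\xi,\xi)$. Each type II point $\xi$ is the Gauss point of some coordinate over $\CC_v$, so (\ref{Split}) yields
\begin{equation}\label{BasePoint}
g_v(x,y)=(x|y)_\xi+g_v(x,\xi)+g_v(y,\xi)-\delta_v(\xi).
\end{equation}
Integrating in $y$, and then in $x$, we get
\begin{equation}\label{Max}
\delta_v(\xi)-g_v(x,\xi)=\int(x|y)_\xi\,d\mu_v(y)\ge0,\qquad\delta_v(\xi)\ge0 .
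\end{equation}
These formulas also show that $|g_v(x,y)-g_v(\xi,y)|\le\rho(x,\xi)$ for $x\in\BHH_v$.

\begin{lemma}[Local Estimates]\label{LocalLemma}
Let $\chi$ be the expression for $\varphi$ in a coordinate defined over a number field. Let $\Phi_v$ be a lift of $\chi$ whose largest coefficient has $v$-adic absolute value $1$, and put $r_v(\chi)=\big|\log|\Res(\Phi_v)|_v\big|+a_v$. Then $\sum_vr_v(\chi)\ll h(\chi)+1$. Moreover there is a constant $c_1=c_1(d)\ge1$ such that for each $R\ge c_1r_v(\chi)$ and all $x,y\in\PP^1(\CC_v)$,

$(A)$ $|\Gamma_v(x)|\le R/2$;

$(B)$ $\lambda_v(\varphi(x),\varphi(y))\ge\lambda_v(x,y)-R$;

$(C)$ if $k\ge1$ is an integer and $\lambda_v(x,y)\ge kR$, then $|\Gamma_v(x)-\Gamma_v(y)|\le2^{-k}R+a_v$.
\end{lemma}

\begin{proof}
The product formula gives $-\sum_v\log|\Res(\Phi_v)|_v=2d\,h(\chi)$, and $\log|\Res(\Phi_v)|_v\le O(a_v)$. This proves the first assertion.

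Write $r=r_v(\chi)$ and $f(x)=\log\|\Phi_v(X)\|-d\log\|X\|$. The identities expressing $\Res(\Phi_v)X_i^{2d-1}$ in terms of the components of $\Phi_v$ give $|f|\ll r$. Since
\[
\Gamma_v=\sum_{j\ge0}d^{-j-1}f\circ\varphi^j-\frac{\log|\Res(\Phi_v)|_v}{2d(d-1)},
\]
we get (A). The quotient $(\Phi_v(X)\wedge\Phi_v(Y))/(X\wedge Y)$ is a polynomial, bounded by $e^{O(a_v)}$ on unit vectors. Together with $|f|\ll r$ this gives (B).

If $r=0$ then $f=0$, and (C) is trivial. Suppose $r>0$ and $\lambda_v(x,y)\ge R$. Choose unit lifts with $\|X-Y\|\le e^{a_v-R}$. If $c_1$ is large, then $\|\Phi_v(X)-\Phi_v(Y)\|<2^{-a_v}\|\Phi_v(X)\|$, so $|f(x)-f(y)|\le a_v$. When $\lambda_v(x,y)\ge kR$, part (B) lets us apply this to $\varphi^j(x),\varphi^j(y)$ for each $j<k$. The terms of the series with $j\ge k$ contribute $O(d^{-k}r)$, and (C) follows.
\end{proof}

\medskip
{\bf A coordinate of small height.}
Put $\gamma_v=-\inf g_v$, the infimum being over pairs in $\PP^1(\CC_v)$, and put $\gamma=\sum_v\gamma_v$. By (G3), $\gamma_v\ge0$.

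\begin{lemma}\label{ModelLemma}
There is a coordinate $u$ over $K'$, with $u(\beta)\ne\infty$, in which the expression $\psi$ for $\varphi$ satisfies
\[
H\ll\gamma+1\ll h_*(\varphi)\le H,\qquad\text{where }H=h(\psi)+1 .
\]
\end{lemma}

\begin{proof}
The set $\varphi^{-2}(\Fix)$ has at least three points. Otherwise two consecutive terms of $\Fix\subseteq\varphi^{-1}(\Fix)\subseteq\varphi^{-2}(\Fix)$ would coincide. Each fixed point would then be totally ramified, hence simple, and there would be $d+1\ge3$ of them. Let $u$ send three points of $\varphi^{-2}(\Fix)$ to $0,1,\infty$, ordered so that $u(\beta)\ne\infty$.

Work in the coordinate $u$. If $x\ne0,1,\infty$ is preperiodic, then
\[
\log|x|_v=g_v(x,\infty)+g_v(1,0)-g_v(x,0)-g_v(1,\infty).
\]
Hence $\log^+|x|_v\le g_v(x,\infty)+g_v(1,0)+2\gamma_v$, and (G1) gives $h(x)\le2\gamma$. The values of $\psi$ at $2d+1$ preperiodic points impose linear equations on its coefficients. The solution space is one-dimensional, because a nonzero form of degree $2d$ has at most $2d$ zeros. Cramer's rule gives $H\ll\gamma+1$.

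Finally, (\ref{Split}) and Lemma \ref{LocalLemma} give $\gamma\ll h(\chi)+1$ for each conjugate $\chi$ of $\varphi$.
\end{proof}

From now on $u$, $\psi$ and $H$ are as in Lemma \ref{ModelLemma}, and \emph{$\lambda_v$ and $\Gamma_v$ refer to the coordinate $u$}. Put $r_v=r_v(\psi)$. Then $\sum_vr_v\ll H$, and for $x\neq y$ we have the usual estimates
\begin{equation}\label{Heights}
h(u(x))=\hh(x)+O(H),\qquad\sum_v\lambda_v(x,y)=\hh(x)+\hh(y)+O(H).
\end{equation}

For $v\notin S$, let $\zeta_v$ be the Gauss point of the original coordinate $z$, and let $p_v=r_v(\varphi)$ be computed in that coordinate. Then $(x|\beta)_{\zeta_v}=\log^+|z(x)|_v$. Lemma \ref{LocalLemma}(A) gives
\begin{equation}\label{ZetaBound}
\delta_v(\zeta_v)\le c_1p_v,\qquad g_v(x,\beta)\le\log^+|z(x)|_v+c_1p_v .
\end{equation}

\begin{lemma}[Minimality Lemma]\label{MinLemma}
If $\PP^1(K)$ contains three distinct points of canonical height at most $\tau$, then $\sum_{v\notin S}p_v\ll H+\tau$.
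\end{lemma}

\begin{proof}
Let $\chi\in K(z)$ be the conjugate of $\varphi$ obtained by moving these points to $0,1,\infty$. By (\ref{Heights}), $\chi$ is conjugate to $\psi$ by a M\"obius map of height $O(H+\tau)$, so $h(\chi)\ll H+\tau$. Minimality gives $p_v\le r_v(\chi)$ for each $v\notin S$. Now apply Lemma \ref{LocalLemma}.
\end{proof}

\section{\bf The Energy Inequality.}\label{EnergySection}

In this section we fix numbers $R_v\ge c_1r_v$, almost all zero, with $\sum_vR_v\ll H$. For an integer $k\ge1$, define the truncated Green's function
\[
g_v^{(k)}(x,y)=\min\big(\lambda_v(x,y),kR_v\big)+\Gamma_v(x)+\Gamma_v(y).
\]
Writing $t^+=\max(t,0)$, we have
\[
g_v=g_v^{(k)}+(\lambda_v-kR_v)^+,\qquad|g_v^{(k)}|\le(k+1)R_v .
\]
For a set $\cY\subset\PP^1(K')$ of $M$ points, define its \emph{discrepancy} and its \emph{excess} at $v$ by
\begin{align*}
D_v(\cY,k)&=\sup_{y\in\PP^1(\CC_v)}\Big|\frac1M\sum_{x\in\cY}g_v^{(k)}(x,y)\Big|,\\
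U_v(\cY,k)&=\sum_{\substack{x,y\in\cY\\x\ne y}}\big(\lambda_v(x,y)-kR_v\big)^+ .
\end{align*}

\begin{proposition}[Energy Inequality]\label{EnergyProp}
Suppose $M\le\min(H,2^k)$, and $\hh(x)\le H/M$ for each $x\in\cY$. Then
\[
\sum_vU_v(\cY,k)\ll kMH,\qquad\sum_vD_v(\cY,k)\ll\frac{kH}{\sqrt M}.
\]
\end{proposition}

\begin{proof}
We attach a probability measure $[x]$ to each $x\in\PP^1(\CC_v)$. If $v$ is finite, it is the Dirac mass at the point at distance $kR_v$ from the Gauss point of $u$, on the path towards $x$. If $v$ is archimedean, it is the uniform measure on the circle $\lambda_v(x,\cdot)=kR_v$; here $kR_v\ge1$. In both cases
\[
\iint\lambda_v\,d[x]\,d[y]=\min\big(\lambda_v(x,y),kR_v\big)+O(a_v).
\]
For finite $v$ this is clear. For archimedean $v$, rotate $x$ to $0$ and use Jensen's formula to get $\int\lambda_v(\cdot,y')\,d[x]=\min(\lambda_v(x,y'),kR_v)+O(1)$; then integrate in $y'$ and use (\ref{Triangle}). Lemma \ref{LocalLemma}(C) and the continuity of $\Gamma_v$ now give
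\begin{equation}\label{Pairing}
\langle[x],[y]\rangle_v=g_v^{(k)}(x,y)+O(R_v/M+a_v)
\end{equation}
for all $x,y$, including $x=y$.

Put $\nu=M^{-1}\sum_{x\in\cY}[x]$ and $E_v=\langle\nu,\nu\rangle_v\ge0$. Separating the diagonal terms in (\ref{Pairing}), we find
\[
E_v+\frac{U_v(\cY,k)}{M^2}\le\frac1{M^2}\sum_{x\ne y}g_v(x,y)+O\Big(\frac{kR_v}M+a_v\Big).
\]
By (G1) and the hypotheses, the sum of the right side over $v$ is $O(kH/M)$. This proves the first bound, and shows that $\sum_vE_v\ll kH/M$.

By (\ref{Pairing}) and the Cauchy-Schwarz inequality for $\langle\cdot,\cdot\rangle_v$,
\[
D_v(\cY,k)\ll\sqrt{E_v\cdot kR_v}+R_v/M+a_v .
\]
Summing over $v$ and using Cauchy-Schwarz again gives the second bound.
\end{proof}

The discrepancy also controls values at points of $\BHH_v$. Suppose $v$ is finite, $\xi\in\BHH_v$, and $\delta_v(\xi)\le(k-1)R_v$. Then
\begin{equation}\label{BerkTest}
\Big|\frac1M\sum_{x\in\cY}g_v(x,\xi)\Big|\le D_v(\cY,k).
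\end{equation}
Indeed, $\lambda_v(x,\xi)\le\lambda_v(\xi,\xi)=\delta_v(\xi)-2\Gamma_v(\xi)\le kR_v$, so $g_v(x,\xi)=g^{(k)}_v(x,\xi)$. The latter is continuous in $\xi$, and $\PP^1(\CC_v)$ is dense in $\BPP_v$.

\section{\bf The Integrality Lemmas.}\label{IntSection}

We will prove Theorem B(A) by contradiction. If it fails, there is a sequence of data $(K,S,\varphi,\cX)$, with $d$ fixed, $\#S$ bounded, $\varphi$ minimal outside $S$, and $\cX\subset K$ finite, along which
\begin{itemize}
\item[(1)] the size of the orbit of $\beta$, which may be infinite, tends to $\infty$;
\item[(2)] $\#\cX\to\infty$;
\item[(3)] $\max_{x\in\cX}\big(\hh(x)+\den_S(x)\big)=o(H)$.
\end{itemize}
We fix such a sequence until the end of \S\ref{LattesSection}, and suppress its index. The symbol $o(H)$ and the word ``eventually'' refer to this sequence.

Necessarily $H\to\infty$. If $H$ were bounded on a subsequence, the points $u(x)$ for $x\in\cX$ would have bounded height and degree by (\ref{Heights}), contradicting Northcott's theorem. By Lemma \ref{MinLemma}, we can assume $\sum_{v\notin S}p_v\ll H$. We may therefore apply \S\ref{EnergySection} with
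\[
R_v=\begin{cases}c_1(r_v+p_v)&\text{if }v\notin S,\\c_1r_v+H&\text{if }v\in S.\end{cases}
\]
For fixed $M\le2^k$, Proposition \ref{EnergyProp} eventually applies to every $M$-element subset of $\cX$.

The first lemma says that the places in $S$ play no role. It is a form of the pigeonhole argument used in \cite{Ba}, \cite{Be} and \cite{Y2}.

\begin{lemma}[First Integrality Lemma]\label{FirstLemma}
For each $0<\eta<1$ there is an $m$ such that eventually, for each $v\in S$ and each $y\in\PP^1(\CC_v)$, all but at most $2m$ points $x\in\cX$ satisfy $|g_v(x,y)|\le\eta H$. Furthermore, $\sum_{v\in S}\gamma_v=o(H)$.
\end{lemma}

\begin{proof}
Take $m=2^k$ with $k\ge3$ large. Since $N_v\gg1$, Proposition \ref{EnergyProp} eventually gives $D_v(\cY,k)\le\eta H$ for each $v\in S$ and each $m$-element set $\cY\subset\cX$. Hence fewer than $m$ points of $\cX$ have $g_v^{(k)}(x,y)>\eta H$, and fewer than $m$ have $g_v^{(k)}(x,y)<-\eta H$. If $\lambda_v(x,y)>kR_v$ then $g_v^{(k)}(x,y)\ge(k-1)R_v\ge2H$. So at the remaining points $g_v(x,y)=g_v^{(k)}(x,y)$, which proves the first assertion.

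Let $v\in S$ and let $b,b'\in\PP^1(\CC_v)$ be distinct. Eventually we can choose first $x$, and then $y$, in $\cX$ so that
\[
g_v(x,b),\quad g_v(x,b'),\quad g_v(y,b),\quad g_v(y,b'),\quad g_v(x,y)
\]
all lie in $[-\eta H,\eta H]$. The Pl\"ucker relation among lifts of the four points gives
\[
g_v(b,b')+g_v(x,y)\ge\min\big(g_v(x,b)+g_v(y,b'),\ g_v(x,b')+g_v(y,b)\big)-\log2 .
\]
Thus $\gamma_v\le3\eta H+\log2$. Since $\eta$ is arbitrary, $\sum_{v\in S}\gamma_v=o(H)$.
\end{proof}

For $v\notin S$, put
\[
\Delta_v=\delta_v(\zeta_v)-g_v(\beta,\zeta_v)=\int\log^+|z|_v\,d\mu_v\ge0 ,
\]
where the second equality is (\ref{Max}). This measures how much of $\mu_v$ lies in the residue class of $\infty$. By (\ref{BasePoint}), for each $x\in\BPP_v$,
\begin{equation}\label{IntFormula}
g_v(x,\beta)=(x|\beta)_{\zeta_v}+g_v(x,\zeta_v)-\Delta_v .
\end{equation}

\begin{lemma}[Second Integrality Lemma]\label{SecondLemma}
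We have
\[
\hh(\beta)+\sum_{v\notin S}\Delta_v=o(H).
\]
\end{lemma}

\begin{proof}
Fix $\eta$ and $k\ge2$, and put $M=2^k$. By Lemma \ref{FirstLemma}, eventually there is an $M$-element set $\cY\subset\cX$ with $|g_v(x,\beta)|\le\eta H$ for all $x\in\cY$ and $v\in S$. For $x\in\cY$, (G1) and (\ref{IntFormula}) give
\[
\hh(x)+\hh(\beta)+\sum_{v\notin S}\Delta_v=\sum_{v\in S}g_v(x,\beta)+\den_S(x)+\sum_{v\notin S}g_v(x,\zeta_v).
\]
Average this over $\cY$. By (\ref{ZetaBound}) we have $\delta_v(\zeta_v)\le R_v$, so (\ref{BerkTest}) applies to $\zeta_v$. Hence
\[
\hh(\beta)+\sum_{v\notin S}\Delta_v\le O\big((\eta+k2^{-k/2})H\big)+o(H).
\]
As $\eta$ and $k$ are arbitrary, the lemma follows.
\end{proof}

Put $\beta_j=\varphi^j(\beta)$, and for $v\notin S$ put $\xi_j=\xi_{j,v}=\varphi^j(\zeta_v)$. When $\Delta_v$ is small, the type II points $\xi_j$ follow the classical points $\beta_j$, in the following sense.

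\begin{lemma}\label{FollowLemma}
For $v\notin S$, $j\ge0$ and $x\in\BPP_v$,
\[
g_v(\xi_j,x)\le g_v(\beta_j,x)+d^j\Delta_v .
\]
\end{lemma}

\begin{proof}
The case $j=0$ follows from (\ref{IntFormula}). Sum it over the $d^j$ preimages of $x$ under $\varphi^j$, and use (G2).
\end{proof}

\section{\bf Expansion Along the Orbit of Infinity.}\label{ExpSection}

Below, $\sum_c$ denotes a sum over the $2d-2$ critical points of $\varphi$, counted with multiplicity. The \emph{critical height} of $\varphi$ is $\hcrit(\varphi)=\sum_c\hh(c)$. The constants $L_v$ in the next lemma are the Lyapunov exponents, and the formula for them is that of DeMarco \cite{De} and Okuyama \cite{Ok}. We derive the properties we need directly.

\begin{lemma}\label{LyapLemma}
There are real numbers $L_v$, almost all zero, with $\sum_vL_v=\hcrit(\varphi)$, such that

$(A)$ $L_v\le(d-1)\gamma_v+\sum_cg_v(x,c)$ for each $v$ and each $x\in\PP^1(\CC_v)$;

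$(B)$ $\delta_v(\varphi(\xi))+L_v\le\delta_v(\xi)+\sum_cg_v(\xi,c)$ for each finite $v$ and each type {\rm II} point $\xi$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a lift over $K'$. Factor its Jacobian determinant as $d\cdot\prod_c(X\wedge Z_c)$, where the $Z_c$ are suitable lifts of the critical points over $K'$. By Euler's identity, the polynomial $(\Phi(X)\wedge\Phi(Y))/(X\wedge Y)$ equals $\prod_c(X\wedge Z_c)$ when $Y=X$. Since $G_v\circ\Phi=dG_v$, it follows that
\begin{equation}\label{Derivative}
\lim_{y\to x}\big(g_v(x,y)-g_v(\varphi(x),\varphi(y))\big)=L_v-\sum_cg_v(x,c),
\end{equation}
where $L_v=\sum_cG_v(Z_c)-(2/d)\log|\Res(\Phi)|_v$. The product formula gives $\sum_vL_v=\hcrit(\varphi)$.

By (G2), $g_v(\varphi(x),\varphi(y))\ge g_v(x,y)-(d-1)\gamma_v$. This proves (A).

For (B), put $\xi'=\varphi(\xi)$. Choose coordinates on the source and target in which $\xi$ and $\xi'$ are the Gauss points, and take a normalized lift of $\varphi$. If $x$ and $y$ lie outside the finitely many residue classes where the reduction of this lift vanishes, then $(\varphi(x)|\varphi(y))_{\xi'}\ge(x|y)_\xi$. For such $x$, (\ref{BasePoint}) and (\ref{Derivative}) give
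\[
L_v-\sum_cg_v(x,c)\le\big(2g_v(x,\xi)-\delta_v(\xi)\big)-\big(2g_v(\varphi(x),\xi')-\delta_v(\xi')\big).
\]
Let $x$ run through a sequence of points in distinct residue classes. Then $x\to\xi$ and $\varphi(x)\to\xi'$ in $\BPP_v$, and the limit is (B).
\end{proof}

Part (B) suggests that $\delta_v$ should drop by about $L_v$ at each step along an equidistributed orbit. This cannot continue for long, since $0\le\delta_v(\xi_j)$ and $\delta_v(\xi_0)\le R_v$. The difficulty is that a very close approach to a critical point can undo many steps, and equidistribution does not exclude one such approach. However, two close approaches to the same critical point make two stretches of the orbit shadow each other, which produces a large excess. This leaves at most $2d-2$ uncontrolled steps, and by (\ref{Max}) each of them multiplies $\delta_v$ by a bounded factor.

\begin{theorem}[Expansion Theorem]\label{ExpansionThm}
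Along our sequence, $\hcrit(\varphi)=o(H)$.
\end{theorem}

\begin{proof}
For $v\in S$, use Lemma \ref{FirstLemma} to choose $x\in\cX$ with $g_v(x,c)\le\eta H$ for each $c$. Lemma \ref{LyapLemma}(A) then shows that $\sum_{v\in S}L_v^+=o(H)$.

To treat the other places, fix an integer $q\ge2$, and put $J=q^4$ and $k=\lceil\log_2(2J)\rceil$. Eventually $\beta_0,\ldots,\beta_{2J-1}$ are distinct, and by Lemma \ref{SecondLemma} their canonical heights are $o(H)$. Divide $\beta_0,\ldots,\beta_{J-1}$ into $q^2$ consecutive blocks $\cY_1,\ldots,\cY_{q^2}$ of $q^2$ points each. Put
\[
U_v=U_v(\{\beta_0,\ldots,\beta_{2J-1}\},k),\qquad D_v=\sum_{i=1}^{q^2}D_v(\cY_i,k).
\]
By Proposition \ref{EnergyProp}, eventually
\begin{equation}\label{UD}
\sum_vU_v\ll kq^4H,\qquad\sum_vD_v\ll kqH .
\end{equation}

Fix $v\notin S$ and a critical point $c$. An interval $A\subseteq\{0,\ldots,J-1\}$ is a union of complete blocks and at most $2q^2$ other indices. Therefore
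\begin{equation}\label{MainPart}
\sum_{j\in A}g_v^{(k)}(\beta_j,c)\le q^2D_v+2q^2(k+1)R_v .
\end{equation}

Next consider the truncation errors $t_j=(\lambda_v(\beta_j,c)-kR_v)^+$ for $0\le j<J$. List the indices as $j_1,\ldots,j_J$ so that $t_{j_1}\ge t_{j_2}\ge\cdots$; only $t_{j_1}$ can be infinite. We call $j_1$ the \emph{exceptional index} of $c$. By (\ref{Triangle}), $(\lambda_v(\beta_i,\beta_j)-kR_v)^+\ge\min(t_i,t_j)$ when $i\ne j$. Hence
\[
\sum_{p=2}^J(p-1)\,t_{j_p}\le U_v .
\]
By Lemma \ref{LocalLemma}(B), each of the $q^2$ pairs $(\beta_{j_1+l},\beta_{j_2+l})$ with $0\le l<q^2$ contributes at least $t_{j_2}-q^2R_v$ to $U_v$. Hence $t_{j_2}\le U_v/q^2+q^2R_v$. Using this bound for $2\le p\le q+1$, and the previous one for $p>q+1$, we obtain
\begin{equation}\label{TailPart}
\sum_{p=2}^Jt_{j_p}\le q\,t_{j_2}+\frac{U_v}q\le\frac{2U_v}q+q^3R_v .
\end{equation}

Now put
\[
W_v=(2d-2)\Big(q^2D_v+2q^2(k+1)R_v+\frac{2U_v}q+q^3R_v+Jd^J\Delta_v\Big).
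\]
Suppose $L_v\ge0$, and let $Y_j=\delta_v(\xi_j)+jL_v\ge0$. Let $0\le i<i'\le J$, and suppose no $j$ with $i\le j<i'$ is the exceptional index of any critical point. Then Lemmas \ref{LyapLemma}(B) and \ref{FollowLemma}, with (\ref{MainPart}) and (\ref{TailPart}), give
\[
Y_{i'}\le Y_i+\sum_{i\le j<i'}\sum_cg_v(\xi_j,c)\le Y_i+W_v .
\]
At an exceptional index we use instead the bound $g_v(\xi_j,c)\le\delta_v(\xi_j)$ from (\ref{Max}). It gives
\[
Y_{j+1}\le(2d-1)\,\delta_v(\xi_j)+jL_v\le(2d-1)\,Y_j .
\]
There are at most $2d-2$ exceptional indices, and $Y_0\le R_v$. Consequently
\[
JL_v\le Y_J\le(2d-1)^{2d-1}(R_v+W_v).
\]

Sum over the places $v\notin S$ with $L_v\ge0$, and divide by $J=q^4$. By (\ref{UD}) and Lemma \ref{SecondLemma},
\[
\limsup\ \frac1H\sum_{v\notin S}L_v^+\ll\frac kq\ll\frac{\log q}q .
\]
Since $q$ is arbitrary, $\hcrit(\varphi)\le\sum_vL_v^+=o(H)$.
\end{proof}

\begin{corollary}\label{LattesCor}
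Eventually $\varphi$ is a flexible Latt\`es map.
\end{corollary}

\begin{proof}
Ingram's theorem (\cite{In}, Theorem 1) says that away from Latt\`es maps, $\hcrit$ is commensurate with any ample height on the moduli space of maps of degree $d$. Such a height is commensurate with $h_*$ (\cite{Si3}, p.~103). Thus $h_*(\varphi)\ll\hcrit(\varphi)+1$ unless $\varphi$ is a Latt\`es map. Since $H\ll h_*(\varphi)$ and $H\to\infty$, Theorem \ref{ExpansionThm} shows that eventually $\varphi$ is a Latt\`es map. The Latt\`es maps of degree $d$ which are not flexible form finitely many conjugacy classes (see \cite{Mi}), so $h_*$ is bounded on them.
\end{proof}

\section{\bf The Crucial Set of a Latt\`es Map.}\label{LattesSection}

So far minimality has entered only through Lemma \ref{MinLemma}, which bounds the size of the resultant. For Latt\`es maps we need to know where the minimum occurs.

We recall Rumely's results over $\CC_v$. The valuation of the resultant of the conjugates of $\varphi$ defines a function $\ordRes_\varphi$ on $\BHH_v$, which is convex on paths (\cite{Ru2}, Theorem 1.1). The set where it is least is denoted $\MinResLoc(\varphi)$. Each point $P$ has an integer weight $w_\varphi(P)\ge0$. If $P\in\BHH_v$ is fixed, its weight is $\deg_\varphi(P)-1$ plus the number of \emph{shearing directions} at $P$. These are the directions which contain a classical fixed point and are moved by $\varphi$. We use three facts.

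\begin{itemize}
\item[(R1)] $\sum_Pw_\varphi(P)=d-1$ (\cite{Ru2}, Theorem 6.2).
\item[(R2)] $\MinResLoc(\varphi)$ is a point or a segment. It consists of the points at which no direction carries more than half the total weight (\cite{Ru2}, Theorem A).
\item[(R3)] At a repelling fixed point $P\in\BHH_v$, a direction which contains a preimage of $P$ contains a classical fixed point. Such a direction has positive surplus multiplicity, so this follows from (\cite{Ru2}, Lemma 2.1).
\end{itemize}

Let $\varphi$ be a flexible Latt\`es map. Then $d=n^2$ with $n\ge2$. There are an elliptic curve $E/\overline{\QQ}$, a quotient map $\pi:E\to E/\{\pm1\}\cong\PP^1$, and a point $T\in E[2]$, such that $\varphi(\pi(Q))=\pi(nQ+T)$. The four branch points of $\pi$ form the postcritical set of $\varphi$, so they are permuted by the absolute Galois group of $K$ (see \cite{Mi}).

Let $v\notin S$; recall that $v\nmid6$. If $|j(E)|_v\le1$, then $\varphi$ has potential good reduction, so $g_v\ge0$ and $\gamma_v=0$. Let $V$ be the set of the remaining places outside $S$. For $v\in V$, Tate's uniformization gives the following description (see \cite{FRL2}, \S5.1).
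\begin{itemize}
\item The tree spanned by the branch points consists of a segment $I\subset\BHH_v$ of length $\ell_v=\frac12\log|j(E)|_v$, with two rays attached at each end.
\item The measure $\mu_v$ is normalized length on $I$.
\item The segment $I$ is a union of $n$ consecutive closed segments $I_1,\ldots,I_n$. The map $\varphi$ takes each of them affinely onto $I$, with slopes alternating between $n$ and $-n$.
\end{itemize}

\begin{proposition}\label{LattesLocus}
For $v\in V$, $\MinResLoc(\varphi)$ is a single point $\zeta_v^*$. It lies on $I$ and is fixed by $\varphi$.
\end{proposition}

\begin{proof}
Each $I_i$ contains exactly one fixed point $P_i$. These points are distinct, since a common endpoint of two of the segments is interior to $I$ and maps to an endpoint of $I$. The local degree is at least the stretching factor in any direction, so $\deg_\varphi(P_i)\ge n$.

Suppose the slope on $I_i$ is negative. Then $P_i$ is interior to $I_i$, and $\varphi$ interchanges the two directions along $I$ at $P_i$. If one of these directions contains an adjacent segment $I_{i\pm1}$, it contains a preimage of $P_i$. By (R3) it is then a shearing direction.

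In each of the $n-1$ pairs of adjacent segments, exactly one has negative slope. Hence
\[
\sum_{i=1}^nw_\varphi(P_i)\ge n(n-1)+(n-1)=d-1 .
\]
By (R1), equality holds, and we have accounted for all the weight. For $1\le i<n$, it follows that $w_\varphi(P_1)+\cdots+w_\varphi(P_i)$ is $in-1$ or $in$. Neither can equal $(n^2-1)/2$, since that would force $n$ to divide $1$. So at each point other than $P_1,\ldots,P_n$, some direction carries more than half the weight. By (R2), $\MinResLoc(\varphi)$ is one of the $P_i$.
\end{proof}

Our map is only assumed minimal over the completion $K_v$ of $K$ at the place below $v$, so $\zeta_v$ need not equal $\zeta_v^*$. Let $\omega_v$ be the positive generator of $\log|K_v^\times|_v$.

\begin{lemma}\label{NearLemma}
For $v\in V$, we have $\rho(\zeta_v,\zeta_v^*)\le\omega_v$.
\end{lemma}

\begin{proof}
In the coordinate $z$, the point $\zeta_v^*$ corresponds to a disc. This disc contains a finite branch point of $\pi$, because $\zeta^*_v$ lies on the path between two branch points. By uniqueness of $\zeta_v^*$, the disc is stable under the absolute Galois group of $K_v$, so it contains all conjugates of that branch point. There are at most four of them and $v\nmid6$, so the disc contains their mean, which lies in $K_v$.

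Thus $\zeta_v^*$ lies on the tree spanned by $\PP^1(K_v)$. The vertices of this tree are the $\GL_2(K_v)$-translates of $\zeta_v$, and its edges have length $\omega_v$. By minimality, $\zeta_v$ minimizes $\ordRes_\varphi$ among the vertices. By convexity and Proposition \ref{LattesLocus}, $\ordRes_\varphi$ is strictly increasing along $[\zeta_v^*,\zeta_v]$. Hence that path contains no vertex other than $\zeta_v$.
\end{proof}

\begin{proof}[Proof of Theorem B(A)]
By Corollary \ref{LattesCor}, we can assume each $\varphi$ in our sequence is a flexible Latt\`es map.

Fix $v\in V$, write $\ell=\ell_v$, and identify $I$ with $[0,\ell]$. If $x,y\in\BPP_v$ retract to $a,b\in I$, then (\ref{BasePoint}) and (\ref{Max}), based at the endpoint $0$, give
\begin{equation}\label{LattesGreen}
g_v(x,y)\ge-\max(a,b)+\frac{a^2+b^2}{2\ell}+\frac\ell3 ,
\end{equation}
with equality when $y\in I$. In particular $\gamma_v=\ell/6$, and $\ell/12\le\delta_v(\xi)\le\ell/3$ for $\xi\in I$. Since $\gamma_v\le R_v$, we have $\sum_{v\in V}\ell_v\ll H$, and (\ref{BerkTest}) applies to each $\xi\in I$ when $k\ge3$.

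We first show that
\begin{equation}\label{SmallConductor}
\sum_{v\in V}\omega_v=o(H).
\end{equation}
The branch points are rational over a Galois extension of $K_v$ of degree dividing $24$. Therefore $\ell$, and the retraction to $I$ of each point of $\PP^1(K)$, lie in $(\omega_v/24)\ZZ$. Fix $k\ge3$ and a set $\cY\subset\cX$ of $2^k$ points. By (\ref{LattesGreen}), the average of $g_v(x,b)$ over $x\in\cY$ is a quadratic polynomial in $b$ on $[0,\omega_v/24]$, with leading coefficient $1/(2\ell)$. Its largest absolute value there is $\gg\omega_v^2/\ell$. Thus $\omega_v^2\ll\ell_vD_v(\cY,k)$. By Cauchy-Schwarz and Proposition \ref{EnergyProp}, eventually
\[
\sum_{v\in V}\omega_v\ll k^{1/2}2^{-k/4}H .
\]
As $k$ is arbitrary, this proves (\ref{SmallConductor}).

The map $\varphi$ is $d$-Lipschitz for $\rho$ and fixes $\zeta_v^*$. By Lemma \ref{NearLemma}, $\rho(\xi_0,\zeta_v^*)\le\omega_v$ and $\rho(\xi_1,\zeta_v^*)\le d\omega_v$. Applying Lemma \ref{FollowLemma} twice, we find that for $v\in V$,
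\[
g_v(\beta_0,\beta_1)\ge g_v(\xi_0,\xi_1)-(d+1)\Delta_v\ge\frac{\ell_v}{12}-(d+1)(\omega_v+\Delta_v).
\]
At the other places outside $S$ we have $g_v\ge0$. Since $\beta_0\ne\beta_1$, (G1) gives
\[
(d+1)\,\hh(\beta)\ge\frac12\sum_{v\in V}\gamma_v-(d+1)\sum_{v\in V}(\omega_v+\Delta_v)-\sum_{v\in S}\gamma_v .
\]
Lemmas \ref{FirstLemma} and \ref{SecondLemma}, with (\ref{SmallConductor}), now show that $\gamma=o(H)$. But $H\ll\gamma+1$ and $H\to\infty$. This contradiction proves Theorem B(A).
\end{proof}

\section{\bf Points of Large Height, and the Main Theorems.}\label{LargeSection}

We now return to a single map $\varphi$, minimal outside $S$. We use the following result from \cite{HS} (see formulas (1)--(3) there), which rests on a quantitative form of Roth's theorem.

\begin{theorem}[Hsia-Silverman]\label{HSThm}
Let $\psi\in K'(u)$ have degree $d\ge2$. Let $a\in K'$ have infinite orbit, and suppose $b\in K'$ is not an exceptional point of $\psi$. Then the number of $n\ge0$ for which $y_n=(\psi^n(a)-b)^{-1}$ satisfies $\sum_{v\in S}\log^+|y_n|_v\ge\frac14h(y_n)$ is at most
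\[
4^{\#S}c_2+\log_d^+\Big(\frac{h(\psi)+\hh_\psi(b)}{\hh_\psi(a)}\Big),
\]
where $c_2$ depends only on $d$ and $[K':\QQ]$.
\end{theorem}

\begin{proposition}\label{LargeProp}
Suppose $\varphi^2$ is not a polynomial, and let $0<\theta\le1$. In any orbit in $\PP^1(K)$, the number of points $x\ne\beta$ with
\[
\hh(x)\ge\theta H\qquad\text{and}\qquad\den_S(x)\le\hh(x)/4
\]
is bounded in terms of $d$, $s$ and $\theta$.
\end{proposition}

\begin{proof}
We can assume the orbit starts at such a point $\alpha$. Then the orbit is infinite, and Lemma \ref{MinLemma} gives $\sum_{v\notin S}p_v\ll H+\hh(\alpha)\ll\hh(\alpha)/\theta$. For $v\notin S$, (\ref{Split}) and (\ref{ZetaBound}) give $\lambda_v(x,\beta)\le\log^+|z(x)|_v+c_1(p_v+r_v)$. By (\ref{Heights}), each point being counted therefore satisfies
\[
\sum_{v\in S}\lambda_v(x,\beta)\ge\frac34\hh(x)+\hh(\beta)-O\big(\hh(\alpha)/\theta\big).
\]
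The canonical height is multiplied by $d$ at each step. After discarding a number of initial points bounded in terms of $d$, $s$ and $\theta$, we have
\begin{equation}\label{Close}
\hh(x)\ge H,\qquad\sum_{v\in S}\lambda_v(x,\beta)\ge\frac12\hh(x)+\hh(\beta).
\end{equation}
Let $B$ be a large constant depending only on $d$ and $s$. We consider three ranges.

First suppose $\hh(x)\le\hh(\beta)/B$. By (\ref{Close}), there is a $v\in S$ with $N_v\lambda_v(x,\beta)\ge\hh(\beta)/\#S$. If two such points $x,x'$ gave the same $v$, then (\ref{Triangle}) and (\ref{Heights}) would yield
\[
\frac{\hh(\beta)}{\#S}\le\log2+\hh(x)+\hh(x')+O(H)\ll\frac{\hh(\beta)}B .
\]
This is impossible for large $B$. So the first range contains at most $\#S$ points.

Next suppose $\hh(\beta)/B<\hh(x)<B(H+\hh(\beta))$. Since $\hh(x)\ge H$, we also have $\hh(x)\ge(H+\hh(\beta))/(2B)$. So this range contains at most $1+\log_d(2B^2)$ points.

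Finally suppose $\hh(x)\ge B(H+\hh(\beta))$. Both $u(x)$ and $u(\beta)$ are finite, as the point $u=\infty$ is preperiodic and differs from $\beta$. Put $y=(u(x)-u(\beta))^{-1}$. Then
\begin{align*}
\lambda_v(x,\beta)&\le\log^+|y|_v+2\log^+|u(\beta)|_v+O(a_v),\\
h(y)&\le\hh(x)+O(H+\hh(\beta)).
\end{align*}
For large $B$, (\ref{Close}) gives $\sum_{v\in S}\log^+|y|_v\ge\frac14h(y)$. The point $\beta$ is not exceptional, because $\varphi^2$ is not a polynomial. Apply Theorem \ref{HSThm} with $b=u(\beta)$, starting from the first point of the orbit in this range. The logarithmic term vanishes, so the range contains $O(1)$ points.
\end{proof}

\begin{proof}[Proof of Theorem B(B)]
Let $C_0\ge2$ and $\varepsilon_0\le1$ be constants for which part (A) holds, and put $\varepsilon=\varepsilon_0/12$. Suppose the orbit of $\infty$ has more than $C_0$ points. Then $\varphi^2$ is not a polynomial. Consider the points $x\neq\infty$ of a given orbit for which $\den_S(x)<\varepsilon(\hh(x)+h_*(\varphi))$.

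If $\hh(x)\le\varepsilon_0h_*(\varphi)/2$, then $\hh(x)+\den_S(x)\le\varepsilon_0h_*(\varphi)$. There are at most $C_0$ such points.

Otherwise $\den_S(x)\le3\varepsilon\hh(x)/\varepsilon_0=\hh(x)/4$. Also $\hh(x)\ge\theta H$ for some $\theta=\theta(d,s)>0$, by Lemma \ref{ModelLemma}. Proposition \ref{LargeProp} bounds the number of these points. Taking $C$ to be the sum of the two bounds, both parts of Theorem B hold with $C$ and $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Theorem B with $K=\QQ$ and $S=\{\infty\}$. An integer $x$ has $\den_S(x)=0$, so it fails the inequality in part (B). If it is also preperiodic, it satisfies the inequality in part (A).
\end{proof}

\noindent{\bf Remark.} Proposition \ref{LargeProp} does not require the orbit of $\infty$ to be long. Hence the remaining case of Silverman's conjecture would follow from the Lang-type bound $\hh(\alpha)\gg h_*(\varphi)$ for points with infinite orbit. That bound is now needed only for maps with a rational preperiodic point whose orbit has at most $C(d)$ elements.

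\section{\bf Examples.}\label{ExSection}

We end with two examples which explain the hypotheses of Theorems A and B.

\medskip
\noindent{\bf Example A.} (Minimality cannot be omitted.)

This example is standard. Let $\varphi(z)\in\QQ(z)$ be a map for which $\infty$ is not preperiodic, and let $\alpha=\varphi(\infty)$. Let $b$ be a common denominator for the first $N$ points in the orbit of $\alpha$. The conjugate $b\,\varphi(z/b)$ again has $\infty$ as a point with infinite orbit, and the orbit of $b\alpha$ under it contains at least $N$ integers.

\medskip
\noindent{\bf Example B.} (What happens when $\infty$ is fixed.)

Let $a$ and $b\ge1$ be coprime integers, and put
\[
\varphi(z)=\frac{z^2+a}{b}.
\]
This map is conjugate to $z^2+a/b^2$, and has good reduction at the primes not dividing $b$. At an odd prime dividing $b$, it moves the Gauss point, and its three fixed points lie in distinct directions there. By (\cite{Ru2}, Proposition 8.3), it is minimal at that prime. Thus $\varphi$ is minimal outside $S=\{2,\infty\}$.

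If $|x|_p>1$ for some prime $p$, then $|\varphi(x)|_p\ge|x|_p^2$. So each preperiodic point in $\QQ$ is an integer, and integrality imposes no condition on such points. A polynomial $z^2+c$ with a preperiodic point in $\QQ$ always has $c=a/b^2$ for some such $a$ and $b$. Hence Theorem B(A), without its hypothesis on the orbit of $\infty$, would imply the uniform boundedness of rational preperiodic points for quadratic polynomials over $\QQ$, which is an open problem.

\end{document}
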